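\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bff}{\mathbf{f}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\si}{\sigma}
\newcommand{\ze}{\zeta}
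\newcommand{\pa}{\partial}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Almost frequency-independent cost for convex polyhedra]
{An $hp$-Galerkin Method of Almost Frequency-Independent Cost
for Scattering by Convex Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Helmholtz equation, large wave number, convex polyhedra, diffraction,
discontinuous $hp$-approximation, hybrid numerical-asymptotic methods,
error estimates}

\subjclass{65N12, 65N15, 65N38, 78A45}

\begin{abstract}
This paper constructs a Galerkin method for the scattering of a plane wave by
a sound-soft convex polyhedron in three dimensions. The trial functions are
discontinuous piecewise polynomials on geometrically graded meshes of the
faces, multiplied by explicit oscillatory factors. The method is stable for
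every wave number $k$, every mesh and every degree. For each $\delta>0$ it is
proved to reach the accuracy $\varepsilon$ with
$O((k/\varepsilon)^\delta)$ unknowns, uniformly in $k\ge1$ and in the
direction of incidence. A regularized version can be assembled and solved in
$O((k/\varepsilon)^\delta)$ operations of exact real arithmetic. The analysis
needs no asymptotic description of diffraction by a vertex. Complex scaling
along the normal cones reduces the problem to integral equations on the edges.
Each interaction in these equations is either small or produces a circular
wave with a slowly varying amplitude.
\end{abstract}

\maketitle

\section{Introduction}\label{sec-1}

Let $D\subset\R^3$ be a bounded open convex polyhedron with boundary $\Ga$.
Let $u^i(x)=e^{\ii kd\cdot x}$ be a plane wave with direction $d$, $|d|=1$, and
wave number $k\ge1$. We consider the following scattering problem for
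$u=u^i+u^s$:
\begin{alignat}{2}
-\Delta u-k^2u&=0&&\qquad\text{in }\R^3\setminus\overline D,\label{e1.1}\\
u&=0&&\qquad\text{on }\Ga,\label{e1.2}\\
\frac{\pa u^s}{\pa|x|}-\ii ku^s&=o(|x|^{-1})&&\qquad\text{as }|x|\to\infty.
\label{e1.3}
\end{alignat}
The solution is determined by its normal derivative $\phi:=\pa u/\pa\bn$ on
$\Ga$, where $\bn$ points out of $D$. We ask how much it costs to compute
$\phi$ to a prescribed accuracy when $k$ is large.

Feng and Wu \cite{fw11} studied sound-soft scattering, truncated by an
absorbing boundary condition, with two aims. One was a method that is stable
without any relation between $k$ and the mesh, which they obtained from
discontinuous elements and a Rellich identity. The other was to lower the cost
at large $k$ by raising the polynomial degree. The mesh conditions for
polynomial methods have since been sharpened \cite{dw15,gs25}, and $hp$-methods
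are now known to be quasi-optimal with $O(k^3)$ unknowns in many situations
\cite{ms11,gms26}. Polynomials on shape-regular meshes have to resolve every
wavelength, so they need about $k^3$ unknowns in the volume and $k^2$ on the
boundary.

Hybrid numerical-asymptotic methods go below these numbers by building
oscillatory factors into the trial space; see the survey \cite{cgls12}. For
convex polygons, Chandler-Wilde and Langdon \cite{cl07} and Hewett, Langdon and
Melenk \cite{hlm13} proved that a power of $\log k$ unknowns suffices. These
two papers are the closest predecessors of the present one. Related results
concern a class of nonconvex polygons \cite{chlt15} and smooth strictly convex
obstacles \cite{dgs07,eo17,gh11}. Smooth strictly convex obstacles and certain
polygons are also the two rigorously analyzed situations named in the recent
survey \cite{gs25}. Polyhedra are harder for three reasons. A wave can be
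diffracted from edge to edge indefinitely, acquiring new phases as it goes. The
field near a vertex has no closed form. Finally, edge waves, vertex waves and
rays that graze an edge merge in overlapping transition regions.

Our goal is a method for all convex polyhedra whose cost grows more slowly than
every power of $k$. For each $\delta>0$ and $0<\varepsilon\le1$ we construct a
space $V_h\subset L^2(\Ga)$, by elementary geometry from the vertices of $D$
and the direction $d$. We prove in Theorem~\ref{thm-main} that the Galerkin
solution $\phi_h\in V_h$ satisfies
\begin{equation}\label{e1.4}
\norm{\phi-\phi_h}_{L^2(\Ga)}\le C\varepsilon,\qquad
\dim V_h\le C(k/\varepsilon)^\delta,
\end{equation}
where $C$ depends only on $D$ and $\delta$. In particular, an error smaller
than any given power of $1/k$ is reached with fewer unknowns than any given
power of $k$. There is no genericity assumption on $D$, and grazing incidence
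is included. Theorem~\ref{thm-cost} gives the same bound for the number of
arithmetic operations. To our knowledge, no estimate of the form \eqref{e1.4}
was known for any polyhedron, not even for a cube.

The main idea is to find the form of the solution without computing any
diffraction coefficient. We continue $u^s$ to complex points along the normal
cones of $D$. Over each face it becomes a family of damped two-dimensional
waves, and these families are coupled through the edges. Waves that travel far
along a face are almost tangential, and an edge returns only a small part of
them. This gives exact integral equations on the edges, in which every
interaction has a Fresnel number. If that number is large, the interaction is
small. Otherwise its output is a circular wave issuing from a vertex, whatever
its input is. Hence a bounded number of iterations describes the solution to
any algebraic accuracy.

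Several ingredients are borrowed. The coercive integral equation is due to
Spence, Chandler-Wilde, Graham and Smyshlyaev \cite{scgs11}. Complex scaling up
to a convex boundary was used by Sj\"ostrand and Zworski \cite{sz95}, and
complex-scaled traces on half-lines appear in \cite{bcfhpt22}. Identity
\eqref{e-global} is a global relation in the sense of Fokas \cite{fokas08}. The
choice of phases is guided by Keller's theory of diffraction \cite{keller62}.
A different integral equation on the edges of a convex polyhedron was proposed
by Asheim and Svensson \cite{as13}. The change of variable in
Lemma~\ref{lem-osc} is classical in uniform asymptotics \cite{bleistein66}.
Lemma~\ref{lem-chart} adapts the analytic parametrizations of Yomdin
\cite{yomdin08} and of Binyamini and Novikov \cite{bn19}.

Section~\ref{sec-2} fixes notation and defines the method.
Section~\ref{sec-3} gives stability estimates for the discrete solution and for
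the complex-scaled field. Section~\ref{sec-4} derives the equations on the
edges. Section~\ref{sec-5} proves the error estimate, and Section~\ref{sec-6}
bounds the number of operations.

\section{Formulation of the $hp$-Galerkin method}\label{sec-2}

\subsection{Notation and preliminaries}
We assume that $0\in D$. Faces $F$ and edges $e$ of $D$ are closed sets, and
distinct faces are not coplanar. We write $H_F$ for the plane of $F$ and
$\bn_F$ for its outward normal. On $\pa F$, $\tau$ denotes the unit conormal
that lies in $H_F$ and points into $F$; on the edge $e$ we also write
$\tau_{F,e}$. Each edge has a chosen endpoint $v_e$ and a unit tangent $t_e$
pointing from $v_e$ into $e$.

The accuracy is governed by a number $L\ge\max\{k,3\}$, and we put
\[
\epsilon:=1/\log L .
\]
The construction also involves fixed integers $m,n\ge1$ and a fixed
$\delta\in(0,1]$. The constants $C,c>0$, and those implied by $\lesssim$,
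$\simeq$ and $O(\cdot)$, may depend on $D,m,n,\delta$, but never on $k,L,d$.
The symbol $C_*$ denotes exponents that depend only on $D$ and $m$. A quantity
is called \emph{moderate} if it is $O(L^{C_*})$.

Let $\Phi_k(x)=e^{\ii k|x|}/(4\pi|x|)$. Green's formula gives
\begin{equation}\label{e-green}
u^s(x)=-\int_\Ga\Phi_k(x-y)\phi(y)\,dy .
\end{equation}
The star-combined operator and its right-hand side are
\begin{align*}
\cA\vp(x)&:=\tfrac12(x\cdot\bn)\vp(x)
+\mathrm{p.v.}\!\int_\Ga(x\cdot\nabla_x-\ii k|x|+1)\Phi_k(x-y)\vp(y)\,dy,\\
f(x)&:=(x\cdot\nabla-\ii k|x|+1)u^i(x).
\end{align*}

\begin{theorem}\label{thm-known}
We have $\cA\phi=f$ and, for all $\vp\in L^2(\Ga)$,
\begin{equation}\label{e-coer}
\re(\cA\vp,\vp)_\Ga\ge\tfrac12\dist(0,\Ga)\norm{\vp}_{L^2(\Ga)}^2,\qquad
\norm{\cA\vp}_{L^2(\Ga)}\lesssim k\norm{\vp}_{L^2(\Ga)}.
\end{equation}
Moreover $\norm{\phi}_{L^q(\Ga)}\lesssim k^3$ for some $q>2$ that depends only
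on $D$.
\end{theorem}

\begin{proof}
The equation and the coercivity are proved in \cite{scgs11} for Lipschitz
domains that are star-shaped with respect to a ball centered at the origin.
The upper bound follows from
$|\nabla(\Phi_k-\Phi_0)(x)|\lesssim\min\{k^2,k/|x|\}$ and the
$L^2$-boundedness of the singular integral with kernel $\nabla\Phi_0$; see
\cite{verchota84}. Coercivity gives $\norm{\phi}_{L^2(\Ga)}\lesssim k$.

Let $S_k$ be the single layer operator. Then $S_0\phi=u^i-(S_k-S_0)\phi$ has
Lipschitz norm $O(k^3)$. On a Lipschitz surface,
$S_0:L^q(\Ga)\to W^{1,q}(\Ga)$ is an isomorphism for all $q$ close to $2$
\cite{verchota84,dk87}. This proves the last assertion.
\end{proof}

\subsection{Formulation of the method}
Let $F$ and $F'$ be faces that contain an edge $e$; the case $F=F'$ is allowed.
The two isometries $H_{F'}\to H_F$ that fix $e$ pointwise are called
\emph{hinge maps}. They include the identity of $H_F$ and its reflection in the
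line of $e$. The meshes are graded by means of the sets
\[
\cG_j:=\{k^{-1}(1+\epsilon)^l:\ l\in\mathbf Z\}\cap[L^{-j},\infty).
\]

We define finite sets of \emph{sources} $W^j_F\subset H_F$ for
$0\le j\le n+1$. The set $W_F^0$ consists of the vertices of $F$ and of the
points $v_e-L\omega_{F,e}$, $e\subset\pa F$, where
\[
\omega_{F,e}:=(d\cdot t_e)\,t_e-\sqrt{1-(d\cdot t_e)^2}\;\tau_{F,e}.
\]
Given the sets $W_F^j$, we proceed as follows.
\begin{itemize}
\item[(i)] $\cL^j_F$ consists of all lines through two points of $W^j_F$,
together with two perpendicular lines in $H_F$ through each point of $W_F^j$.
\item[(ii)] $Z_e^j$ is a subset of the line of $e$. It consists of the
orthogonal projections of the points of $W_F^j$ and of the intersections with
the lines of $\cL_F^j$ not parallel to $e$, for both faces $F\supset e$.
\item[(iii)] The \emph{nodes of level $j$} on $e$ are its endpoints and those
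of its points whose distance from some point of $Z_e^j$ belongs to $\cG_n$.
An interval between consecutive nodes is a \emph{segment of level $j$} if its
distance from $Z^j_e$ is at least $\min\cG_n$.
\item[(iv)] $W_F^{j+1}$ consists of the points of $H_F$ obtained by applying
two successive hinge maps to a point of $W^j_{F'}$ or to a node of level $j$ on
$\pa F'$, for any face $F'$.
\end{itemize}
Finally, cut each face $F$ along all lines that are parallel to a line of
$\cL_F^{n+1}$ at a distance belonging to $\cG_m$. One of the resulting convex
polygons is an \emph{element} if it contains a disc of radius $L^{-m}$ and its
distance from every line of $\cL_F^{n+1}$ is at least $\min\cG_m$. Elements are
assigned the level $n+1$. Segments and elements are both called \emph{cells}.

Let $\cP_p(K)$ be the polynomials of degree at most $p$ on $K$. The space $V_h$
consists of the functions that vanish outside the elements and, on each element
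$K\subset F$, have the form
\[
a_0e^{\ii kd\cdot x}+\sum_{w\in W_F^{n+1}}e^{\ii k|x-w|}a_w(x),
\qquad a_0\in\mathbf C,\quad a_w\in\cP_p(K).
\]
The method reads: find $\phi_h\in V_h$ such that
\begin{equation}\label{e-gal}
(\cA\phi_h,\vp)_\Ga=(f,\vp)_\Ga\qquad\forall\vp\in V_h .
\end{equation}

We record some consequences of the construction. Each point of $Z^j_e$ creates
$O(\log^2L)$ nodes, and each line creates $O(\log^2L)$ cuts. By induction on
$j$, the numbers of sources, nodes and polygons are $O(\log^CL)$. Therefore
\begin{equation}\label{e-dim}
\dim V_h\lesssim p^2\log^CL .
\end{equation}
The segments of any one level cover the edges up to a set of length
$O(L^{-n}\log^CL)$. The elements cover $\Ga$ up to a set of area
$O(L^{-m}\log^CL)$. If $K\subset F$ is a cell of level $j$ and $x,x'\in K$, then
\begin{equation}\label{e-mesh}
|x-x'|\le\epsilon|x-w|\quad\forall w\in W_F^j,\qquad
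|\ell(x)-\ell(x')|\le\epsilon|\ell(x)|,
\end{equation}
where $\ell$ is the signed distance from any line of $\cL_F^j$.

\section{Stability estimates}\label{sec-3}

Theorem~\ref{thm-known} and C\'ea's lemma give stability without any mesh
condition.

\begin{theorem}\label{thm-sta}
For all $k,L,m,n,p$, problem \eqref{e-gal} has a unique solution, and
\begin{equation}\label{e-cea}
\norm{\phi_h}_{L^2(\Ga)}\lesssim k,\qquad
\norm{\phi-\phi_h}_{L^2(\Ga)}\lesssim
k\inf_{\vp\in V_h}\norm{\phi-\vp}_{L^2(\Ga)}.
\end{equation}
\end{theorem}

It remains to approximate $\phi$. We assume that $L$ is large and make two
normalizations, which stay in force until the end of Section~\ref{sec-52}.

First, we replace $d$ by a unit vector at distance $O(L^{-4})$ from it such that
\begin{equation}\label{e-nongr}
|d\cdot\bn_F|\ge L^{-4}\qquad\text{for all faces }F.
\end{equation}
By \eqref{e-coer} this changes $\phi$ by $O(L^{-2})$ in $L^2(\Ga)$. It changes
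the vectors $\omega_{F,e}$ by $O(L^{-2})$. The sources and cells remain those
of the original direction.

Second, we dilate everything by the factor $k$. The wave number becomes $1$,
the edges have length $\simeq k$, and the $L^2(\Ga)$-norm of a normal
derivative is unchanged. For the dilated source $w\in W_F^0$ that belongs to
the edge $e$, Taylor's formula gives
\begin{equation}\label{e-far}
|y-w|=kL+\omega_{F,e}\cdot(y-v_e)+O(1).
\end{equation}
This holds for real or complex $y$ within distance $O(k)$ of $v_e$. Here and
below, $|y-w|$ for complex $y$ means the analytic continuation of the distance.

Put $\si:=e^{\ii\pi/6}$. For $x\in\Ga$ let
\[
N(x):=\{\nu\in\R^3:\ (x-y)\cdot\nu\ge0\ \ \forall y\in D\}
\]
be the normal cone. For an edge $e$, let $N_e$ be the plane sector generated by
the normals of its two faces. Then $N_e\subset N(x)$ for all $x\in e$.

\begin{lemma}\label{lem-scale}
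The function $u^s$ continues to a holomorphic solution of $(\Delta+1)u^s=0$
near the points $x+\si\nu$ with $x\in\Ga$ and $0\ne\nu\in N(x)$, and
$u^s(x+\si\nu)\to-u^i(x)$ as $\nu\to0$. The function
$G(x,\nu):=(|u^s|+|\nabla u^s|)(x+\si\nu)$ has moderate $L^2$-norm on each of
the sets
\[
F\times\R_+\bn_F,\qquad e\times\R_+\bn_F\ \ (e\subset F),\qquad
\{x\}\times N_e\ \ (\text{uniformly in }x\in e).
\]
\end{lemma}

\begin{proof}
For $y\in\Ga$ put $X=x+\si\nu-y$ and $\varrho^2=|x-y|^2+|\nu|^2$. In
\[
X\cdot X=|x-y|^2+2\si\,(x-y)\cdot\nu+\si^2|\nu|^2
\]
the coefficients of $1,\si,\si^2$ are nonnegative. Hence
$\arg(X\cdot X)\in[0,\pi/3]$, $|X\cdot X|\simeq\varrho^2$, and
$\im\sqrt{X\cdot X}\gtrsim|\nu|^2/(k+|\nu|)$. Thus \eqref{e-green} provides the
continuation. The limit at $\nu=0$ follows because the kernel is
$O(|x-y|^{-1})$ and $\phi\in L^q(\Ga)$ with $q>2$. Moreover,
\[
G(x,\nu)\lesssim k\,e^{-c|\nu|/k}\int_\Ga\varrho^{-2}|\phi(y)|\,dy .
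\]

We apply Schur's test to the kernel $\varrho^{-2}$. For fixed $\nu$, its norm
from $L^2(\Ga)$ to $L^2(F)$ is $O(\log(2+k/|\nu|))$. This settles the first
set. For the second set, let $\rho(y)$ be the distance from the line of $e$.
With $r=|\nu|$,
\[
\int_e\int_0^\infty\varrho^{-2}r^{-1/2}\,dr\,dx\lesssim\rho(y)^{-1/2},\qquad
\int_\Ga\varrho^{-2}\rho(y)^{-1/2}\,dy\lesssim r^{-1/2}.
\]
The last bound holds because the integral of $\rho^{-1/2}$ over
$\Ga\cap B(x,t)$ is $O(t^{3/2})$. For the third set we use
\[
\int_{N_e}\varrho^{-2}|\nu|^{-1}d\nu\lesssim|x-y|^{-1},\qquad
\int_\Ga\varrho^{-2}|x-y|^{-1}dy\lesssim|\nu|^{-1}.\qedhere
\]
\end{proof}

For $x\in F$ and $r>0$ define
\[
U_F(x,r):=u^s(x+\si r\bn_F)+u^i(x)E_F(r),\qquad
E_F(r):=e^{\ii\si|d\cdot\bn_F|r}.
\]
By \eqref{e-nongr}, $E_F$ has moderate norm in $H^1(\R_+)$. Therefore
$U_F\in H^1(F\times\R_+)$, and
\begin{equation}\label{e-prism}
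(\Delta_x+\si^{-2}\pa_r^2+1)U_F=0,\qquad U_F(x,0)=0 .
\end{equation}
The function $u$ extends analytically across the interior of $F$ by odd
reflection. In the interior of $F$ we therefore have
\begin{equation}\label{e-phi}
\phi=\phi_0+\si^{-1}\pa_rU_F(\cdot,0),\qquad
\phi_0:=\ii\,(d\cdot\bn_F-|d\cdot\bn_F|)\,u^i .
\end{equation}

We identify a function of $r>0$ with its unitary sine transform, a function of
$\eta>0$. Let $X^t$ be the space with norm
$\norm{(1+\eta)^t\,\cdot\,}_{L^2(\R_+)}$, and let
$\cH:=X^{1/2}\times X^{-1/2}$. Let $\cE$ be the disjoint union of the
boundaries $\pa F$. The \emph{edge data} are
\[
\bg=(g,g'):=(U_F,\pa_\tau U_F)\qquad\text{on }\pa F .
\]
Lemma~\ref{lem-scale} shows that $\bg$ has moderate norm in
$L^2(\cE;X^1\times X^0)$, and hence in $L^1(\cE;\cH)$.

\section{Integral equations on the edges}\label{sec-4}

In this section we express $U_F$ through $\bg$ by a formula in which every term
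contains one interaction with an edge.

\subsection{Reflection by an edge}
Fix an edge $e$ with faces $F_1,F_2$, and write $\tau_j=\tau_{F_j,e}$. The
sector $N_e$ is bounded by the rays $\R_+\bn_{F_j}$, and its outward normal on
the $j$th ray is $\tau_j$. We denote by $v_j$ the trace of a function $v$ on
that ray.

For $\la$ in the sector $\Lambda:=\{-\pi/12<\arg\la<7\pi/12\}$ put
\[
\mu:=-\ii\si\la,\qquad\Theta:=\sqrt{\mu^2+\eta^2},\qquad
\ka:=\ii\si^{-1}\Theta,\qquad\beta:=|\la|+\eta .
\]
Then $|\arg\mu|<5\pi/12$, $\ka^2=\la^2+e^{2\pi\ii/3}\eta^2$, and $\arg\ka$ lies
between $\arg\la$ and $\pi/3$. Consequently
$|\ka|\simeq|\ka+\la|\simeq\beta$, and the argument of
$\ka-\la=e^{2\pi\ii/3}\eta^2/(\ka+\la)$ lies in $[\pi/12,3\pi/4]$. Hence
\begin{equation}\label{e-damp}
|e^{\ii s(\ka-\la)}|\le e^{-c|s|\eta^2/\beta}\qquad
\text{for }s\in\Sigma:=\{|\arg s|<\pi/24\}\cup\{0\}.
\end{equation}

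Let $\cV:=\{v\in H^1(N_e):\ v_1,v_2\in X^{1/2}\}$. With unlabelled norms and
inner products taken in $L^2$, we set
\begin{align*}
\norm{v}_\la^2&:=\norm{\nabla v}^2+|\la|^2\norm{v}^2
+\sum_j\Vert\beta^{1/2}v_j\Vert^2,\\
a_\la(v,w)&:=(\nabla v,\nabla w)+\mu^2(v,w)+\sum_j(\Theta v_j,w_j).
\end{align*}
Since $\arg\Theta$ lies between $0$ and $\arg\mu$,
\begin{equation}\label{e-seccoer}
\re\bigl(e^{-\ii\arg\mu}a_\la(v,v)\bigr)\gtrsim\norm{v}_\la^2 .
\end{equation}
The solution operator of $a_\la$ is therefore uniformly bounded in these norms
and holomorphic in $\la\in\Lambda$. For $A=(A_1,A_2)\in(X^{1/2})^2$, let
$v\in\cV$ solve
\[
a_\la(v,w)=2\sum_j(\Theta A_j,w_j)\qquad\forall w\in\cV,
\]
and put $\cR(\la)A:=(v_1-A_1,v_2-A_2)$. This operator maps incoming amplitudes
to outgoing ones. The next lemma says that it is small on waves that have
already travelled a long distance $s'$.

\begin{lemma}\label{lem-gain}
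For $\la\in\Lambda$ and $s'\in\Sigma$,
\[
\Vert\beta^{1/2}\cR(\la)e^{\ii s'(\ka-\la)}A\Vert
\lesssim(1+|\la s'|)^{-3/4}\Vert\beta^{1/2}A\Vert .
\]
\end{lemma}

\begin{proof}
By dilating $N_e$ we may assume $|\la|=1$. From \eqref{e-seccoer} we have
$\Vert\beta^{1/2}\cR A\Vert\lesssim\Vert\beta^{1/2}A\Vert$. We claim that
\begin{equation}\label{e-low}
\Vert\beta^{1/2}\cR A\Vert\lesssim B:=\int_0^1\eta|A(\eta)|\,d\eta
\qquad\text{if $A=0$ for $\eta>1$.}
\end{equation}
The lemma then follows by splitting $A$ at $\eta=1$ and using \eqref{e-damp},
because
\[
\Bigl(\int_0^1\eta^2e^{-c|s'|\eta^2}d\eta\Bigr)^{1/2}+e^{-c|s'|}
\lesssim(1+|s'|)^{-3/4}.
\]

To prove \eqref{e-low} we may assume $A_2=0$. Write points of $N_e$ as
$\nu=s\tau_1+r\bn_{F_1}$, so that $s\le0$. The function
\[
v^0(\nu):=\sqrt{2/\pi}\int_0^1A_1(\eta)\sin(\eta r)e^{\Theta s}\,d\eta
\]
belongs to $H^1(N_e)$ and solves $(-\Delta+\mu^2)v^0=0$. On the first ray it has
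trace $A_1$ and outward derivative $\Theta A_1$.

Let $\chi$ be a smooth function of the polar angle, equal to $1$ near the first
ray and to $0$ near the second. On the support of $\nabla\chi$ we have
$|s|\simeq|\nu|$, and therefore
\[
|v^0|\lesssim B|\nu|e^{-c|\nu|},\qquad|\nabla v^0|\lesssim Be^{-c|\nu|}.
\]
Thus $\chi v^0\in\cV$ and
$|[\Delta,\chi]v^0|\lesssim B|\nu|^{-1}e^{-c|\nu|}$. The last function has norm
$O(B)$ in $L^{3/2}(N_e)$, and $H^1(N_e)\subset L^3(N_e)$. Since
$a_\la(v-\chi v^0,w)=([\Delta,\chi]v^0,w)$, we get
$\norm{v-\chi v^0}_\la\lesssim B$. The traces of $v-\chi v^0$ are $\cR A$, which
proves \eqref{e-low}.
\end{proof}

\subsection{The kernels and the representation formula}
For $Z\in\R$ and $s,s'\ge0$ put
\[
S:=s+s',\qquad R:=\sqrt{Z^2+S^2},\qquad\cN:=Ss'/R .
\]
We call $\cN$ the \emph{Fresnel number}. We shall continue functions of
$(Z,s,s')$ to the complex set
\begin{equation}\label{e-nbhd}
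|\tilde Z-Z|\le cR,\qquad|\tilde s-s|\le cs,\qquad|\tilde s'-s'|\le cs' ,
\end{equation}
where $c$ is a small constant. If $s$ or $s'$ is zero, that variable stays fixed.

\begin{lemma}\label{lem-contour}
Let $b(\ze,\la,s,s')$ take values in a Hilbert space. Suppose that it is a
polynomial in $\ze$, continuous for
$(\la,s,s')\in\Lambda\times\Sigma\times\Sigma$, and holomorphic in $\la$, in
$s\ne0$ and in $s'\ne0$. Suppose also that
$\norm{b}\le b_0(|\la|^{-1/2}+|\la|^4)$ when $\ze^2+\la^2=1$. For $S>0$ define
\begin{equation}\label{e-kernel}
\cK:=\int_\R e^{\ii\ze Z+\ii\la S}\,b(\ze,\la,s,s')\,\frac{d\ze}{\la},
\qquad\la=\sqrt{1-\ze^2}\in\R_+\cup\ii\R_+ .
\end{equation}
Then $\cK$ extends continuously to all points with $R>0$. The function
$e^{-\ii R}\cK$ extends holomorphically to \eqref{e-nbhd}, where its norm is
$O(b_0(1+R^{-4}))$.

If $\norm{b}\lesssim(1+|\la|)^4(1+|\la s'|)^{-3/4}$, then at real points with
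$R\gtrsim1$,
\begin{equation}\label{e-size}
\norm{\cK}\lesssim R^{-1/2}(1+\cN)^{-3/4}.
\end{equation}
\end{lemma}

\begin{proof}
By symmetry let $Z\ge0$, and write $Z=R\cos\alpha_0$, $S=R\sin\alpha_0$ with
$0<\alpha_0\le\pi/2$. Substitute $\ze=\cos\alpha$, $\la=\sin\alpha$. The
integral becomes $\int e^{\ii R\cos(\alpha-\alpha_0)}b\,d\alpha$ along the path
$\ii\infty\to0\to\pi\to\pi-\ii\infty$. Let $\cC$ be the fixed contour formed by
the two arcs
\[
\gamma=\ii t-\tfrac1{10}\tanh t\quad(t\ge0),\qquad
\gamma=t-\tfrac{\ii}{10}\tan t\quad(0\le t<\pi/2).
\]
For $\alpha=\alpha_1+\ii\alpha_2$ we have
\begin{gather*}
\sin\alpha=\sin\alpha_1\cosh\alpha_2+\ii\cos\alpha_1\sinh\alpha_2,\\
\im\cos(\alpha-\alpha_0)=-\sin(\alpha_1-\alpha_0)\sinh\alpha_2 .
\end{gather*}
By the first formula, $\arg\sin\alpha\in[-\pi/24,13\pi/24]$ on $\alpha_0+\cC$
and between this contour and the original path. By the second, the integrand
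decays rapidly at infinity in that region. The singularities at $0$ and $\pi$
are integrable. Cauchy's theorem gives
\begin{equation}\label{e-sd}
e^{-\ii R}\cK=\int_\cC e^{\ii R(\cos\gamma-1)}\,
b\bigl(\cos(\alpha_0+\gamma),\sin(\alpha_0+\gamma),s,s'\bigr)\,d\gamma .
\end{equation}

On $\cC$, uniformly for $0\le\alpha_0\le\pi/2$,
\begin{gather*}
\im\cos\gamma\gtrsim|\cos\gamma-1|\gtrsim|\gamma|^2,\\
|\sin(\alpha_0+\gamma)|\simeq\bigl(\alpha_0+\min\{1,|\gamma|\}\bigr)
e^{|\im\gamma|}.
\end{gather*}
On the set \eqref{e-nbhd}, $R$ and $\alpha_0$ change by factors $1+O(c)$, and
hence so does $\sin(\alpha_0+\gamma)$. For small $c$ this sine stays in
$\Lambda$, and the modulus of the exponential in \eqref{e-sd} stays below
$e^{-c'R|\cos\gamma-1|}$ for some $c'>0$. This gives the holomorphic extension
and its bound. Dominated convergence gives continuity at $S=0$.

Finally, $|\la|\gtrsim\alpha_0\ge S/R$ on the contour, and
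$\int_\cC e^{-c'R|\cos\gamma-1|+4|\im\gamma|}|d\gamma|\lesssim R^{-1/2}$ for
$R\gtrsim1$. This proves \eqref{e-size}.
\end{proof}

In each face $F\supset e$ we use the coordinates $(z,s)$ defined by
$x=v_e+zt_e+s\tau_{F,e}$. Let $F,F'\supset e$, where possibly $F=F'$, and let
$x=(z,s)\in F$ and $y=(z',s')\in F'$. Let $\iota:H_{F'}\to H_F$ be the hinge map
with $\iota y=(z',-s')$. With $Z=z-z'$ we then have
\[
R=|x-\iota y|.
\]
Suppose that $y\in\pa F'\setminus e$, and let $v$ be an endpoint of $e$ nearest
to $y$. The polygon $F'$ is convex, with angles smaller than $\pi$. Therefore
\begin{equation}\label{e-geom}
|y-v|\simeq s'\le R,\qquad|x-v|\le R+|y-v|\lesssim R .
\end{equation}
Let $\cE'\subset\cE$ consist of the points at distance at least $1$ from both
endpoints of their edge.

\begin{theorem}\label{thm-rep}
Consider either of the following two cases:
\begin{itemize}
\item[(a)] $x\in\cE'\cap\pa F$ and $\Psi(x)=\bg(x)$;
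\item[(b)] $x\in F$, $\dist(x,\pa F)\ge L^{-m}$ and $\Psi(x)=\phi(x)-\phi_0(x)$.
\end{itemize}
Then
\begin{align}\label{e-rep}
\Psi(x)=\sum_{e\subset\pa F}\Bigl(&\sum_{F'\supset e}\int_{\pa F'\setminus e}
\cK_1(x,y)\bg(y)\,dy\\
&+\int_{\pa F\setminus e}\cK_2(x,y)e^{\ii\omega_{F,e}\cdot y}\,dy
+\sum_{v\in\pa e}\cK_3(x,v)\Bigr).\nonumber
\end{align}
Once the edges, faces and vertices involved are fixed, each $\cK_i$ is a
function of $(Z,s,s')$. The function $e^{-\ii R}\cK_i$ extends holomorphically
to \eqref{e-nbhd} with a moderate bound. In case (a), $\cK_1$ satisfies
\eqref{e-size} as an operator on $\cH$.
\end{theorem}

The kernel $\cK_3$ depends on the solution. Only the stated properties will be
used.

\begin{proof}
\emph{Step 1: Identities on a face.} The function $U_F$ is smooth on
$F\times(0,\infty)$. Test \eqref{e-prism} with $\vp(x)\psi(r)$, where
$\psi\in C_c^\infty(\R_+)$, extend to $\psi\in H_0^1(\R_+)$ by density, and take
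sine transforms. For almost every $\eta$, $U_F(\cdot,\eta)\in H^1(F)$ then
solves
\[
(\Delta+1+e^{2\pi\ii/3}\eta^2)U_F=0
\]
with Cauchy data $(g,g')$ in $L^2(\pa F)$.

Fix $e\subset\pa F$. For a function $\psi$ on $e$ write
$\widehat\psi(\ze)=\int_ee^{-\ii\ze z}\psi\,dz$. Let $\la=\sqrt{1-\ze^2}$ as in
\eqref{e-kernel}, and put
\[
A_F^\pm:=\tfrac12\bigl(\widehat g\pm\widehat{g'}/(\ii\ka)\bigr).
\]
The two-dimensional fundamental solution is
$\frac{\ii}{4\pi}\int e^{\ii\ze(z-z')+\ii\ka|s-s'|}\ka^{-1}d\ze$. Green's
representation formula on $F$ therefore reads
\begin{equation}\label{e-sum}
U_F=\sum_{e\subset\pa F}U_{F,e},\qquad
U_{F,e}(x)=\frac1{2\pi}\int_\R e^{\ii\ze z+\ii\ka s}A_F^+\,d\ze .
\end{equation}

Let $(\tau_z,\tau_s)$ be the components of $\tau$. Green's second identity for
$U_F$ and the solution $e^{-\ii\ze z+\ii\ka s}$ gives
\begin{equation}\label{e-global}
2\ii\ka A_F^-=\int_{\pa F\setminus e}e^{-\ii\ze z'+\ii\ka s'}
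\bigl(g'+\ii(\ze\tau_z-\ka\tau_s)g\bigr)\,dy .
\end{equation}
Write $\omega=\omega_{F,e}$ and $\la_0=\sqrt{1-(d\cdot t_e)^2}\ge L^{-4}$. On
$e$ we have $u^i=c_0e^{\ii\omega\cdot y}$ with $|c_0|=1$. The same identity for
$e^{\ii\omega\cdot y}$ and $e^{-\ii\ze z+\ii\la s}$ gives
\begin{equation}\label{e-global0}
(\la+\la_0)\widehat{u^i}=c_0\int_{\pa F\setminus e}e^{-\ii\ze z'+\ii\la s'}
(\omega\cdot\tau+\ze\tau_z-\la\tau_s)e^{\ii\omega\cdot y}\,dy .
\end{equation}

\emph{Step 2: Coupling through the sector.} For $0\le z\le|e|$ and
$\nu\in N_e$ put $Y(z,\nu):=u^s(v_e+zt_e+\si\nu)$. Then
$(\pa_z^2+\si^{-2}\Delta_\nu+1)Y=0$. Two integrations by parts in $z$ yield
\begin{equation}\label{e-cap}
(-\Delta_\nu+\mu^2)\widehat Y=f_e:=
\si^2\bigl[e^{-\ii\ze z}(\pa_zY+\ii\ze Y)\bigr]_{z=0}^{z=|e|}.
\end{equation}
We use the index $j$ for quantities belonging to $F_j$. On the $j$th ray,
$\widehat Y$ has trace $\widehat{g_j}-\widehat{u^i}E_j$ and outward derivative
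$\si\bigl(\widehat{g_j'}-\ii(d\cdot\tau_j)\widehat{u^i}E_j\bigr)$. By
Lemma~\ref{lem-scale}, $\widehat Y\in H^1(N_e)$ and all these data are square
integrable. The weak form of \eqref{e-cap} holds for test functions that vanish
near $\nu=0$. Such functions are dense in $H^1(N_e)$, so it holds for all test
functions.

Let $E:=\chi E_1(|\nu|)+(1-\chi)E_2(|\nu|)$, with $\chi$ as in the proof of
Lemma~\ref{lem-gain}. Since $E_1(0)=E_2(0)$, $E$ has moderate norm in
$H^1(N_e)$. The function $v:=\widehat Y+\widehat{u^i}E$ has traces
$\widehat{g_j}=A_j^++A_j^-$, so $v\in\cV$. Using
$\si\widehat{g'_j}+\Theta\widehat{g_j}=2\Theta A_j^-$, we find
\begin{align*}
a_\la(v,w)&=2\sum_j(\Theta A_j^-,w_j)+\widehat{u^i}\,\ell_\la(w)+(f_e,w),\\
\ell_\la(w)&:=(\nabla E,\nabla w)+\mu^2(E,w)
-\ii\si\sum_j(d\cdot\tau_j)(E_j,w_j).
\end{align*}
Let $\mathcal S(\la)$ map a functional to the two traces of the corresponding
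solution for $a_\la$. Then
\begin{equation}\label{e-scat}
A^+=\cR(\la)A^-+\widehat{u^i}\,\mathcal S(\la)\ell_\la+\mathcal S(\la)f_e .
\end{equation}

\emph{Step 3: Bounds for the symbols.} Insert \eqref{e-global},
\eqref{e-global0} and \eqref{e-cap} into \eqref{e-scat}, and the result into
\eqref{e-sum}. For $s>0$ all integrals converge absolutely. We obtain a formula
of the form \eqref{e-rep} for $U_F(x)$, with kernels of the form
\eqref{e-kernel}. Up to constant factors, the three symbols are
$e^{\ii s(\ka-\la)}$ times the $F$-components of
\begin{gather*}
\cR(\la)e^{\ii s'(\ka-\la)}\frac\la\ka
\bigl(g'+\ii(\ze\tau_z-\ka\tau_s)g\bigr),\\
\frac{\la\,(\omega\cdot\tau+\ze\tau_z-\la\tau_s)}{\la+\la_0}\,
\mathcal S(\la)\ell_\la,\qquad
\la\,\mathcal S(\la)(\pa_zY+\ii\ze Y)\big|_{z=0\text{ or }|e|}.
\end{gather*}
In the first expression the argument of $\cR$ is placed in the
$F'$-component. All three have the analyticity required in
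Lemma~\ref{lem-contour}.

We estimate them in $X^{1/2}$, using $1+\eta\le\max\{1,|\la|^{-1}\}\beta$. For
the first one, this inequality is used twice. Together with
$|\ka|\simeq\beta$ and Lemma~\ref{lem-gain} it gives
\[
\Bigl\Vert\cR(\la)e^{\ii s'(\ka-\la)}\frac\la\ka\,A\Bigr\Vert_{X^{1/2}}
\lesssim\max\{1,|\la|\}(1+|\la s'|)^{-3/4}\norm{A}_{X^{-1/2}}.
\]
So the first symbol is
$O\bigl((1+|\la|)^2(1+|\la s'|)^{-3/4}\norm{(g,g')}_\cH\bigr)$.

Next, $|\ell_\la(w)|\lesssim L^{C_*}(|\la|^{-1/2}+|\la|)\norm{w}_\la$ and
$|\la+\la_0|\gtrsim|\la|+\la_0$. So the second symbol is
$O(L^{C_*}(1+|\la|)^2)$. By Lemma~\ref{lem-scale} and
$\norm{w}\le|\la|^{-1}\norm{w}_\la$, the third is
$O(L^{C_*}(|\la|^{-1/2}+|\la|))$.

\emph{Step 4: Taking traces.} A derivative in $x$ multiplies a symbol by a
linear combination of $\ze$ and $\ka$. This multiplication has norm
$O(1+|\la|)$ from $X^{1/2}$ to $X^{-1/2}$. In case (a) we have $R\gtrsim1$ by
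\eqref{e-geom}. Lemma~\ref{lem-contour} allows us to let $x$ tend to $\pa F$,
and it gives all the assertions.

In case (b) we apply the functional
$A\mapsto\sqrt{2/\pi}\int_0^\infty\eta A\,d\eta$, which represents $\pa_r$ at
$r=0$. By \eqref{e-damp}, its composition with $e^{\ii s(\ka-\la)}$ has norm
$O(|s|^{-1}+|\la/s|^{1/2})$ on $X^{1/2}$. Since $R\ge s\ge L^{-m}$, the
assertions follow from \eqref{e-phi} and Lemma~\ref{lem-contour}.
\end{proof}

\section{Error estimates}\label{sec-5}

We first show that the integrals in \eqref{e-rep} preserve the form of the trial
functions. We then approximate $\bg$ by a finite iteration, and finally $\phi$.

\subsection{Oscillatory integrals over a segment}
For a cell $K$ of dimension $r\in\{1,2\}$, choose an affine map $\Xi$ such that
\[
\Xi([-c,c]^r)\subset K\subset\Xi([-1,1]^r).
\]
John's theorem permits this with an absolute constant $c>0$, and for a segment
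we take $c=1$. Let $K^*$ be the image under $\Xi$ of the complex polydisc of
radius $10$. An affine function varies on $K^*$ by at most a constant times its
variation on $K$.

\begin{definition}
Let $K\subset F$ be a cell of level $j$. A \emph{$Q$-wave} on $K$ is a function
$\sum_{w\in W_F^j}e^{\ii|x-w|}a_w(x)$ whose amplitudes $a_w$, scalar or
$\cH$-valued, are holomorphic on $K^*$ and bounded there by $e^Q$.
\end{definition}

We call a holomorphic function \emph{stable} if it equals a real constant,
possibly zero, times $1+O(\epsilon)$. Products of stable functions are stable,
and so are quotients with nonzero denominator. So are sums and square roots of
stable functions with nonnegative constants. By \eqref{e-mesh}, the functions
$|x-w|$ and $\ell(x)$ appearing there are stable on $K^*$.

In the rest of this section, $K$ is either a segment contained in $\cE'$ or an
element, and we use case (a) or case (b) of Theorem~\ref{thm-rep} accordingly.
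By \eqref{e-mesh} and \eqref{e-geom}, moving $x$ within $K^*$ keeps $(Z,s,s')$
in the set \eqref{e-nbhd}. The same is true if, in addition, $y$ moves within
$J^*$ for a segment $J$.

\begin{lemma}\label{lem-osc}
Let $\cK$ be one of the kernels $\cK_1,\cK_2$. Let $\psi$ be a $Q$-wave on a
segment $J$ of level $j$ in its domain of integration, where
$\log L\le Q\le L$. If $K$ has level greater than $j$, then
$\int_J\cK(x,y)\psi(y)\,dy$ differs from a $(CQ\log L)$-wave on $K$ by at most
$e^{-Q}$.
\end{lemma}

\begin{proof}
It suffices to treat one term of $\psi$, with error $e^{-2Q}$. After applying
$\iota$ we have to study
\[
I(x)=\int_Je^{\ii(|x-y|+|y-w|)}A(x,y)\,dy,\qquad J=[a,b]\subset H_F,
\]
where $A$ is holomorphic and bounded by $e^{CQ}$ on $K^*\times J^*$. The points
$a,b,w$ and the reflection of $w$ in the line of $J$ all belong to $W_F^{j+1}$.
In particular, $K$ lies on one side of that line or within it. Reflecting $w$
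if necessary, we choose coordinates in which
\[
y=(t,0),\qquad x=(x_1,x_2),\qquad w=(w_1,-w_2),\qquad x_2,w_2\ge0,
\]
with $t$ increasing from $a$ to $b$.

\emph{Step 1: A change of variable.} Put $r=|x-y|$, $r'=|y-w|$ and
$r_0=|x-w|$. Let $\theta,\theta'\in[0,\pi]$ be the polar angles of $x-y$ and
$y-w$, and define
\[
\xi:=2\sin\frac{\theta-\theta'}2\,\Bigl(\frac{rr'}{r+r'+r_0}\Bigr)^{1/2}.
\]
The law of cosines gives $r+r'=r_0+\xi^2$. Since
$\pa_t(r+r')=\cos\theta'-\cos\theta$, we obtain
\[
\pa_t\xi=\frac12\Bigl(\sin\frac\theta2\cos\frac{\theta'}2
+\cos\frac\theta2\sin\frac{\theta'}2\Bigr)
\Bigl(\frac{r+r'+r_0}{rr'}\Bigr)^{1/2}.
\]

We claim that $\pa_t\xi$ extends to a stable function on $K^*\times J^*$. By
\eqref{e-mesh} and \eqref{e-geom}, $r,r',r_0$ and $x_2$ are stable. Of the two
functions $r\pm(x_1-t)$, one is at least $r$ at a given real point, and so it
is stable. The other is stable because their product is $x_2^2$. Hence
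$\cos(\theta/2)$ and $\sin(\theta/2)$, which are the square roots of
$(r\pm(x_1-t))/(2r)$, are stable. The same argument applies to $\theta'$, and
the claim follows.

Let $\xi_a(x)$ and $\xi_b(x)$ be the values of $\xi$ at $y=a$ and $y=b$. At
$y=a$,
\[
\xi_a^2=\frac{2r'(r-X)}{r+r'+r_0},
\]
where $X$ is the component of $x-a$ along $a-w$. The perpendicular component is
the signed distance from the line through $w$ and $a$, and is stable. As above,
$r-X$ is stable. Since $\xi_a$ is continuous on $K$, it is stable too, and
likewise $\xi_b$.

Thus $\xi=\xi_a+\int_a^y\pa_t\xi\,dt$ is holomorphic on $K^*\times J^*$, the
identity $r+r'=r_0+\xi^2$ persists there, and $h(x):=\xi_b-\xi_a$ is stable. At
real points $\xi^2\le2r\lesssim L$. Hence $|\xi|\lesssim L^{1/2}$ on
$K^*\times J^*$.

\emph{Step 2: Evaluation of the integral.} Suppose first that $h\le1/L$ at some
point of $K$. Then $\xi^2-\xi_a^2=O(1)$ on $K^*\times J^*$, and
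\[
I(x)=e^{\ii|x-a|}e^{\ii|a-w|}\int_Je^{\ii(\xi^2-\xi_a^2)}A\,dy
\]
is already a $CQ$-wave.

Otherwise put $\vartheta=(\xi-\xi_a)/h$. Then
$\pa_t\vartheta=(1+O(\epsilon))/|J|$. So $t$ is a holomorphic function of
$x\in K^*$ and $|\vartheta|\le3$, with $y\in J^*$. Expand
$A\,\pa t/\pa\vartheta$ in powers of $\vartheta$. For $x\in K$, up to an error
$e^{-2Q}$,
\[
I(x)=e^{\ii r_0}\sum_{l\le CQ}c_l(x)\,h^{-l-1}
\int_{\xi_a}^{\xi_b}e^{\ii\xi^2}(\xi-\xi_a)^l\,d\xi ,
\]
where the $c_l$ are holomorphic and bounded by $e^{CQ}$ on $K^*$.

If $X=0$ or $|\arg(\pm X)|\le\pi/4$, Cauchy's theorem gives
\begin{gather*}
\int_0^Xe^{\ii\xi^2}\xi^l\,d\xi=f_l^\pm(0)-e^{\ii X^2}f_l^\pm(X),\\
f_l^\pm(X):=\int_0^{\pm e^{\ii\pi/4}\infty}
e^{\ii(2X\rho+\rho^2)}(X+\rho)^l\,d\rho .
\end{gather*}
The functions $f_l^\pm$ are entire, and
$|f_l^\pm(X)|\le(C(|X|+l+1))^{l+1}$ for these $X$. Since $\xi_a$ and $\xi_b$
are stable, each stays in one of the two sectors on all of $K^*$.

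Expanding $(\xi-\xi_a)^l$, we obtain a combination of
\[
e^{\ii r_0}=e^{\ii|x-w|},\qquad
e^{\ii(r_0+\xi_a^2)}=e^{\ii|a-w|}e^{\ii|x-a|},\qquad
e^{\ii(r_0+\xi_b^2)}=e^{\ii|b-w|}e^{\ii|x-b|}.
\]
Its coefficients are holomorphic on $K^*$ and bounded by $e^{CQ\log L}$.
\end{proof}

\subsection{Approximation of the edge data and of the normal derivative}
\label{sec-52}
Put
\[
P:=L^{\delta/4}.
\]
Let $\Psi_0$ be the right-hand side of \eqref{e-rep} with $\bg$ replaced by zero
on $\cE'$. It has a moderate bound.

We shall use the following estimate. For real $y$, for a source $w$ of the
level of $K$, and for $x\in K^*$,
\begin{equation}\label{e-lip}
\bigl|R-|x-w|\bigr|
=\Bigl|\frac{(w-\iota y)\cdot(2x-w-\iota y)}{R+|x-w|}\Bigr|
\lesssim|\iota y-w| .
\end{equation}
It holds because $R$ and $|x-w|$ are stable.

\begin{lemma}\label{lem-rest}
If $K$ has level at least $1$, then $\Psi_0$ differs from a $(CP\log L)$-wave
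on $K$ by $O(L^{C_*-n})$.
\end{lemma}

\begin{proof}
The terms $\cK_3(x,v)$ are $P$-waves with source $v$. If $y\notin\cE'$, then
$y$ is within distance $1$ of a vertex $v'$ of its face, and
$\iota v'\in W_F^1$. By \eqref{e-lip}, the integrals over such $y$ are
$P$-waves with sources $\iota v'$.

There remain the integrals of $\cK_2$ over $\cE'$. The endpoints of the
components of $\cE'$ are nodes of every level. So $\cE'$ is a union of segments
of level $0$, up to a set of length $O(L^{1-n}\log^CL)$. That set contributes
$O(L^{C_*-n})$. On each of the segments, $e^{\ii\omega_{F,e}\cdot y}$ is a
$P$-wave by \eqref{e-far}, and Lemma~\ref{lem-osc} applies.
\end{proof}

\begin{lemma}\label{lem-edge}
There is a function $\bff$ on $\cE'$ that is a $(CP\log^nL)$-wave on each
segment of level $n$, vanishes elsewhere, and satisfies
\[
\norm{\bg-\bff}_{L^1(\cE';\cH)}\lesssim L^{C_*}P^{-n/5}.
\]
\end{lemma}

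\begin{proof}
Divide $\cE'$ into intervals at the points whose distance from an endpoint of
their edge is a power of $1+\epsilon$. These points are nodes of every level.
Consider a term with $\cK_1$ in \eqref{e-rep}, and two such intervals $I\ni x$
and $I'\ni y$. By \eqref{e-geom}, applied to both faces, each of $s,s',R$
changes by at most a factor $1+O(\epsilon)$ on $I\times I'$. We call the pair
\emph{far} if $\cN\ge P$ on $I\times I'$. Otherwise we call it \emph{near}, and
then $\cN\lesssim P$ on $I\times I'$.

Let $T$ be the integral operator formed by all far pairs in all these terms.
Then
\begin{equation}\label{e-fix}
\bg=T\bg+\bb\qquad\text{on }\cE',
\end{equation}
where $\bb$ is the sum of $\Psi_0$ and the contributions of the near pairs. By
Theorem~\ref{thm-rep}, $\bg$ and $\bb$ have moderate norms in
$L^\infty(\cE';\cH)$.

\emph{Step 1: Far pairs are small.} We have $s'^2/R\le\cN\le s'$. On a far
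pair, \eqref{e-size} therefore gives
\[
\norm{\cK_1}\lesssim\frac{\cN^{1/2}}{s'}\,\cN^{-3/4}\le\frac{P^{-1/4}}{s'},
\qquad s'\ge P .
\]
Integrating in $y$ and using $s'\simeq|y-v|$, we obtain, for large $L$,
\begin{equation}\label{e-T}
\norm{T}_{L^\infty\to L^\infty}\le CP^{-1/4}\log L\le P^{-1/5},\qquad
\norm{T}_{L^1\to L^\infty}\le1 .
\end{equation}

\emph{Step 2: Near pairs produce vertex waves.} Let $(I,I')$ be near, let
$K\subset I$ be a segment, and let $y\in I'$. With $v$ as in \eqref{e-geom}, we
claim that
\begin{equation}\label{e-near}
\bigl|\im(R-|x-v|)\bigr|\lesssim P\qquad\text{for }x\in K^* .
\end{equation}
Fix a small constant $c_1$ and a real point of $K$. If $S\ge c_1R$ there, then
$|y-v|\simeq s'\lesssim\cN\lesssim P$, and \eqref{e-near} follows from
\eqref{e-lip}.

Otherwise move the origin of the coordinate $z$ to $v$. Then
$|z'|\lesssim s'\le c_1R$, and we may orient the axis so that $z\simeq R$. The
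function $H(Z,S):=\sqrt{Z^2+S^2}-Z$ satisfies $|\nabla H|\lesssim|S/Z|$ for
complex arguments with $\re Z>0$ and $|S|\le|Z|/2$. Hence on $K^*$,
\[
\bigl|R-|x-v|+z'\bigr|=|H(z-z',s+s')-H(z,s)|\lesssim s'\,|S/R|\lesssim P .
\]
Since $z'$ is real, \eqref{e-near} follows.

Consequently $e^{-\ii|x-v|}\cK_1(x,y)$ is holomorphic and bounded by $e^{CP}$
on $K^*$. Integration against $\bg(y)$ shows that the near pairs contribute a
$CP$-wave. By Lemma~\ref{lem-rest}, $\bb$ differs by $O(L^{C_*-n})$ from a
$(CP\log L)$-wave on each segment of level at least $1$ in $\cE'$.

\emph{Step 3: Iteration.} Start with $\bff_0=0$. Suppose that $\bff_{j-1}$ is a
$(CP\log^{j-1}L)$-wave on each segment of level $j-1$ in $\cE'$, and zero
elsewhere. By Lemma~\ref{lem-osc} and Step 2, on each segment of level $j$ in
$\cE'$ there is a $(CP\log^jL)$-wave within $O(L^{C_*-n})$ of
$T\bff_{j-1}+\bb$. Let $\bff_j$ equal these waves, and let it be zero off these
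segments.

By \eqref{e-T} and induction, $\norm{\bff_j}_{L^\infty}\lesssim L^{C_*}$ with
an exponent independent of $j$. The uncovered part of $\cE'$ has length
$O(L^{1-n}\log^CL)$. So $\mathbf r_j:=T\bff_{j-1}+\bb-\bff_j$ satisfies
$\norm{\mathbf r_j}_{L^1}\lesssim L^{C_*-n}$. From \eqref{e-fix},
\[
\bg-\bff_n=T^n\bg+\sum_{j=1}^nT^{n-j}\mathbf r_j .
\]
By \eqref{e-T}, the $L^1$-norm of the right-hand side is
$O(L^{C_*}(P^{-n/5}+L^{-n}))$. We take $\bff=\bff_n$.
\end{proof}

\begin{lemma}\label{lem-face}
Let $p=\lceil L^{\delta/3}\rceil$. On each element $K\subset F$ there are
polynomials $a_w\in\cP_p(K)$, bounded by $e^p$ on $K$, such that
\[
\Bigl\Vert\phi-\phi_0-\sum_{w\in W_F^{n+1}}e^{\ii|x-w|}a_w
\Bigr\Vert_{L^\infty(K)}\lesssim L^{C_*-n\delta/20}.
\]
\end{lemma}

\begin{proof}
Use case (b) of Theorem~\ref{thm-rep}, and replace $\bg$ by $\bff$ on $\cE'$.
By Lemma~\ref{lem-edge} the error is $O(L^{C_*}P^{-n/5})$. By
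Lemmas~\ref{lem-osc} and \ref{lem-rest}, what remains is within $O(L^{C_*-n})$
of a $Q$-wave with $Q=CP\log^{n+1}L$.

Replace each amplitude by its Taylor polynomial of degree $p$ at the center of
$K^*$. By Cauchy's estimates the error on $K$ is $O(e^Q5^{-p})$. This is
negligible, because $Q=o(p)$.
\end{proof}

\subsection{Error estimates for $\phi-\phi_h$}
We return to the original length scale and the original direction $d$. We can
now state the main result.

\begin{theorem}\label{thm-main}
Let $D$ be a bounded convex polyhedron. There are integers $m$ and $n_0$,
depending only on $D$, with the following property. Let $0<\delta\le1$,
$n=\lceil n_0/\delta\rceil$ and $p=\lceil L^{\delta/3}\rceil$. Then for all
$k\ge1$, all unit vectors $d$ and all $L\ge\max\{k,3\}$, the solution of
\eqref{e-gal} satisfies
\begin{equation}\label{e-main}
\norm{\phi-\phi_h}_{L^2(\Ga)}\le CL^{-1},\qquad\dim V_h\le CL^\delta ,
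\end{equation}
where $C$ depends only on $D$ and $\delta$. The choice $L=3k/\varepsilon$ gives
\eqref{e1.4}.
\end{theorem}

\begin{proof}
The bound on the dimension follows from \eqref{e-dim}. For bounded $L$ the
error bound follows from \eqref{e-cea}, so let $L$ be large.

Undo the dilation in Lemma~\ref{lem-face}, and restore the original direction
in the exponential factor of $\phi_0$. The latter change is
$O(k^2L^{-4})=O(L^{-2})$. Setting the approximation equal to zero outside the
elements, we obtain $\vp_*\in V_h$. On the part of $\Ga$ not covered by
elements we use H\"older's inequality and the $L^q$-bound of
Theorem~\ref{thm-known}. Altogether,
\[
\norm{\phi-\vp_*}_{L^2(\Ga)}\lesssim L^{-2}+L^{C_*-n\delta/20}
+L^3\bigl(L^{-m}\log^CL\bigr)^{\frac12-\frac1q}.
\]
First choose $m$ with $m(\frac12-\frac1q)\ge6$. This fixes $C_*$. Then choose
$n_0\ge20(C_*+2)$. We obtain
\begin{equation}\label{e-best}
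\norm{\phi-\vp_*}_{L^2(\Ga)}\lesssim L^{-2},
\end{equation}
and \eqref{e-cea} completes the proof.
\end{proof}

\begin{remark}
(a) The far field pattern is
$-\frac1{4\pi}\int_\Ga e^{-\ii k\hat x\cdot y}\phi(y)\,dy$. Replacing $\phi$ by
$\phi_h$ changes it by $O(1/L)$, uniformly in the direction of observation
$\hat x$.

(b) The complex scaling and the operators $\cR$ and $T$ occur only in the
proof. The method itself uses nothing but $\cA$ and elementary functions.

(c) The Dirichlet condition supplies the factor $\eta$ in \eqref{e-low}. This
gives the exponent $3/4>1/2$ that is needed for \eqref{e-T}. Our proof does not
cover sound-hard or nonconvex polyhedra.
\end{remark}

\section{The number of arithmetic operations}\label{sec-6}

The matrix entries of \eqref{e-gal} are oscillatory integrals in four variables,
and the natural generators of $V_h$ may be nearly dependent. We show that
neither fact spoils the bound on the cost.

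We work in exact real arithmetic. Arithmetic operations, comparisons and
elementary functions have unit cost, and so does finding the roots of a
polynomial of bounded degree. A semialgebraic set or function has \emph{bounded
complexity} if it is described by a bounded number of polynomials of bounded
degree, with arbitrary real coefficients. Evaluation, quantifier elimination
and cylindrical decomposition of such objects take $O(1)$ operations and
produce objects of bounded complexity \cite{bpr06}.

We call a function on $(0,1)^r$ \emph{tame} if it extends holomorphically to the
polydisc $\{|t_i|<3\}$ in the form $c(1+\vartheta)$, with $c\in\R$ and
$|\vartheta|\le1/10$.

\begin{lemma}\label{lem-chart}
Let $r$ be fixed and $M\ge2$. Let a bounded number of real semialgebraic
functions $f_j$ on $(0,1)^r$ of bounded complexity be given. In $O(M^r)$
operations one can construct $O(M^r)$ semialgebraic diffeomorphisms $\chi$ of
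bounded complexity from $(0,1)^r$ onto disjoint subsets of $(0,1)^r$, with the
following properties. The images have total measure $1-O(e^{-M})$. The
component $\chi_1$ is an affine function of $t_1$. All components of $\chi$ and
all $f_j\circ\chi$ are tame.
\end{lemma}

\begin{proof}
We use induction on $r$, the case $r=0$ being trivial. Write the variables as
$(x,y)\in(0,1)^{r-1}\times(0,1)$. There are nonzero polynomials $\Pi_0(x,y)$
and $\Pi(x,y,Z)$, the latter squarefree in $Z$, such that on $\{\Pi_0\ne0\}$
every $f_j$ is continuous and is a root of $\Pi$.

Let $\mathcal F$ consist of $y$, $y-1$, $\Pi_0$, and the discriminant and the
nonzero coefficients of $\Pi$ as a polynomial in $Z$. Let $\rho_i(x)$ be the
complex roots in $y$ of the members of $\mathcal F$, ordered lexicographically
for each member. Apply the induction hypothesis to $\re\rho_i$, $\im\rho_i$,
$\re(\rho_i-\rho_l)$, and the leading coefficients in $y$ of the members of
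$\mathcal F$.

Over one of the resulting charts, the order of the numbers $\re\rho_i$ is
constant. For consecutive distinct values $0\le\alpha(x)<\alpha'(x)\le1$ put
$y=\alpha+s(\alpha'-\alpha)$. Divide $e^{-M}\le s\le1-e^{-M}$ into $O(M)$
intervals on which $s$ and $1-s$ are tame as affine functions of $t_r$.

Each $y-\re\rho_i$ has one of the forms
\[
(\alpha-\re\rho_i)+s(\alpha'-\alpha),\qquad
-(\re\rho_i-\alpha')-(1-s)(\alpha'-\alpha),
\]
where all brackets are nonnegative. On the polydisc it is therefore a nonzero
real constant times $1+\vartheta$, with $|\vartheta|\le0.21$. Since $\im\rho_i$
is tame, the continuation of $y-\rho_i$ has modulus comparable to a positive
constant. By factorization, so does every member of $\mathcal F$.

The roots of $\Pi$ are thus simple and holomorphic on the polydisc, and each
$f_j\circ\chi$ is one of them. A root $Z$ vanishes either identically or
nowhere. In the second case, at each point two terms of $\Pi$ have comparable
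moduli. So $\log|Z|$ lies in a bounded number of intervals of bounded length,
and by connectedness it has bounded oscillation.

By the Borel--Carath\'eodory inequality, the gradients of $\log Z$ and $\log y$
are bounded on the polydisc of radius $2$. Dividing the cube into a bounded
number of equal subcubes and rescaling makes these functions tame.
\end{proof}

\begin{lemma}\label{lem-quad}
Let $\psi$ and $G$ be semialgebraic functions on $(0,1)^r$ of bounded
complexity, with $0\le\psi\le1$ and $|G|\le e^M$. Let $\Pi$ be a product of at
most $M$ affine functions with bounded coefficients. For every real $k$, the
integral $\int e^{\ii k\psi}G\,\Pi\,dx$ can be computed with error at most
$(1+|k|)e^{-M}$ in $O(M^{C_r})$ operations, where $C_r$ depends only on $r$.
\end{lemma}

\begin{proof}
We may assume that $G$ is real. Since
\[
e^{\ii k\psi}=1+\ii k\int_0^1e^{\ii kt}\,\mathbf 1_{\{t<\psi\}}\,dt,
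\]
we may add one variable and assume that the phase is zero or is the first
coordinate.

Apply Lemma~\ref{lem-chart} to $G$, with $CM$ in place of $M$. The uncovered
set is then negligible. On each chart the integrand is an exponential with
affine phase in $t_1$, times a function that is holomorphic and bounded by
$e^{CM}$ on the polydisc of radius $2$. Tensor Chebyshev interpolation with
$O(M)$ points in each direction approximates this function on $[0,1]^r$ to
accuracy $e^{-CM}$, for any prescribed $C$. The product of the interpolant and
the exponential is integrated in closed form.
\end{proof}

\begin{theorem}\label{thm-cost}
Let $D$ be a bounded convex polyhedron and $\delta>0$. For all $k\ge1$, all unit
vectors $d$ and all $0<\varepsilon\le1$, one can compute
$\tilde\phi_h\in V_h$ with
\[
\Vert\phi-\tilde\phi_h\Vert_{L^2(\Ga)}\le C\varepsilon
\]
in at most $C(k/\varepsilon)^\delta$ operations. Here $V_h$ is a space of
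Section~\ref{sec-2}, and $C$ depends only on $D$ and $\delta$.
\end{theorem}

\begin{proof}
Take $L=3k/\varepsilon$, which we may assume large, and take the space of
Theorem~\ref{thm-main} with a smaller exponent $\delta'$. Its sources and
elements are constructed in $O(\log^CL)$ operations.

As generators $\vp_l$ we use the oscillatory factors times monomials in fixed
affine coordinates on each face, restricted to one element. The coordinates
are scaled to lie in $[-1,1]$. Every element contains a disc of radius
$L^{-m}$. By Lemma~\ref{lem-face}, the function $\vp_*$ in \eqref{e-best}
therefore has a coefficient vector $\mathbf c_*$ with
$|\mathbf c_*|\le e^{Cp\log L}$. Put $\rho:=e^{-p\log^2L}$.

\emph{Step 1: Assembly.} In $(\cA\vp_l,\vp_{l'})_\Ga$ we omit the region
$|x-y|<\rho^3$ from the double integral. This causes an error
$O(L^C\rho^{3/2})$. Indeed, suppose that $x$ has distance at least $\rho^3$ from
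the edges and from the boundary of the support of $\vp_l$. Then the omitted
region is a flat disc, on which $\vp_l$ has Lipschitz constant $O(L)$ and
$\nabla\Phi_0$ is odd. The omitted integral at $x$ is thus $O(L^C\rho^3)$. The
remaining points $x$ form a set of area $O(\rho^3)$. There we use the
Cauchy--Schwarz inequality and the uniform $L^2$-bound $O(k)$ for the truncated
singular integrals.

After triangulating the elements, all matrix entries and all entries of the
right-hand side are sums of integrals of the type in Lemma~\ref{lem-quad}. Take
$M=C\log(1/\rho)$. We obtain a matrix $\tilde{\mathbf A}$ and a vector
$\tilde{\mathbf f}$ that differ from the exact ones by at most $\rho/2$, in the
spectral and Euclidean norms respectively.

\emph{Step 2: Solution.} Solve
$(\tilde{\mathbf A}+\rho I)\mathbf c=\tilde{\mathbf f}$ by Gaussian
elimination. By \eqref{e-coer} the matrix has positive definite Hermitian part.
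Put $\tilde\phi_h=\sum_lc_l\vp_l$ and $\mathbf e=\mathbf c-\mathbf c_*$. Testing
the equation for $\mathbf e$ with $\mathbf e$ gives, with norms in $L^2(\Ga)$,
\[
c\Vert\tilde\phi_h-\vp_*\Vert^2+\frac\rho2|\mathbf e|^2
\le Ck\norm{\phi-\vp_*}\Vert\tilde\phi_h-\vp_*\Vert
+2\rho(1+|\mathbf c_*|)|\mathbf e| .
\]
Hence
\[
\Vert\tilde\phi_h-\vp_*\Vert\lesssim kL^{-2}+\rho^{1/2}(1+|\mathbf c_*|)
\lesssim L^{-1}.
\]
Together with \eqref{e-best} this proves the error bound.

The total number of operations is $O(p^{C_0}\log^CL)$, with an absolute
constant $C_0$. Since $p=\lceil L^{\delta'/3}\rceil$, it suffices to take
$\delta'=\min\{1,\delta/C_0\}$.
\end{proof}

\begin{remark}
Theorems~\ref{thm-main} and \ref{thm-cost} concern growth in $k$ and
$1/\varepsilon$. The number of sources rises very quickly with $n$, so the
constants are large, and we make no claim about the practical efficiency of the
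space as defined here. We do not know whether a power of
$\log(k/\varepsilon)$ unknowns suffices, as it does for convex polygons.
\end{remark}

\begin{thebibliography}{99}

\bibitem{as13}
A. Asheim and U. P. Svensson, \emph{An integral equation formulation for the
diffraction from convex plates and polyhedra}, J. Acoust. Soc. Am. 133 (2013),
3681--3691.

\bibitem{bpr06}
S. Basu, R. Pollack and M.-F. Roy, \emph{Algorithms in Real Algebraic
Geometry}, 2nd ed., Springer, 2006.

\bibitem{bn19}
G. Binyamini and D. Novikov, \emph{Complex cellular structures}, Ann. of Math.
190 (2019), 145--248.

\bibitem{bleistein66}
N. Bleistein, \emph{Uniform asymptotic expansions of integrals with stationary
point near algebraic singularity}, Comm. Pure Appl. Math. 19 (1966), 353--370.

\bibitem{bcfhpt22}
A.-S. Bonnet-Ben Dhia, S. N. Chandler-Wilde, S. Fliss, C. Hazard, K.-M. Perfekt
and Y. Tjandrawidjaja, \emph{The complex-scaled half-space matching method},
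SIAM J. Math. Anal. 54 (2022), 512--557.

\bibitem{cgls12}
S. N. Chandler-Wilde, I. G. Graham, S. Langdon and E. A. Spence,
\emph{Numerical-asymptotic boundary integral methods in high-frequency acoustic
scattering}, Acta Numer. 21 (2012), 89--305.

\bibitem{chlt15}
S. N. Chandler-Wilde, D. P. Hewett, S. Langdon and A. Twigger, \emph{A high
frequency boundary element method for scattering by a class of nonconvex
obstacles}, Numer. Math. 129 (2015), 647--689.

\bibitem{cl07}
S. N. Chandler-Wilde and S. Langdon, \emph{A Galerkin boundary element method
for high frequency scattering by convex polygons}, SIAM J. Numer. Anal. 45
(2007), 610--640.

\bibitem{dk87}
B. E. J. Dahlberg and C. E. Kenig, \emph{Hardy spaces and the Neumann problem
in $L^p$ for Laplace's equation in Lipschitz domains}, Ann. of Math. 125
(1987), 437--465.

\bibitem{dgs07}
V. Dom\'inguez, I. G. Graham and V. P. Smyshlyaev, \emph{A hybrid
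numerical-asymptotic boundary integral method for high-frequency acoustic
scattering}, Numer. Math. 106 (2007), 471--510.

\bibitem{dw15}
Y. Du and H. Wu, \emph{Preasymptotic error analysis of higher order FEM and
CIP-FEM for Helmholtz equation with high wave number}, SIAM J. Numer. Anal. 53
(2015), 782--804.

\bibitem{eo17}
F. Ecevit and H. \c{C}. \"Ozen, \emph{Frequency-adapted Galerkin boundary
element methods for convex scattering problems}, Numer. Math. 135 (2017),
27--71.

\bibitem{fw11}
X. Feng and H. Wu, \emph{$hp$-discontinuous Galerkin methods for the Helmholtz
equation with large wave number}, Math. Comp. 80 (2011), 1997--2024.

\bibitem{fokas08}
A. S. Fokas, \emph{A Unified Approach to Boundary Value Problems}, SIAM, 2008.

\bibitem{gms26}
J. Galkowski, M. Meliani and E. A. Spence, \emph{The $hp$-FEM does not suffer
from the pollution effect for piecewise-smooth Helmholtz problems with Gevrey
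regularity at boundaries}, arXiv:2607.16073.

\bibitem{gs25}
J. Galkowski and E. A. Spence, \emph{Numerical analysis of the high-frequency
Helmholtz equation using semiclassical analysis}, arXiv:2511.15287.

\bibitem{gh11}
M. Ganesh and S. C. Hawkins, \emph{A fully discrete Galerkin method for high
frequency exterior acoustic scattering in three dimensions}, J. Comput. Phys.
230 (2011), 104--125.

\bibitem{hlm13}
D. P. Hewett, S. Langdon and J. M. Melenk, \emph{A high frequency $hp$ boundary
element method for scattering by convex polygons}, SIAM J. Numer. Anal. 51
(2013), 629--653.

\bibitem{keller62}
J. B. Keller, \emph{Geometrical theory of diffraction}, J. Opt. Soc. Amer. 52
(1962), 116--130.

\bibitem{ms11}
J. M. Melenk and S. Sauter, \emph{Wavenumber explicit convergence analysis for
Galerkin discretizations of the Helmholtz equation}, SIAM J. Numer. Anal. 49
(2011), 1210--1243.

\bibitem{sz95}
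J. Sj\"ostrand and M. Zworski, \emph{The complex scaling method for scattering
by strictly convex obstacles}, Ark. Mat. 33 (1995), 135--172.

\bibitem{scgs11}
E. A. Spence, S. N. Chandler-Wilde, I. G. Graham and V. P. Smyshlyaev, \emph{A
new frequency-uniform coercive boundary integral equation for acoustic
scattering}, Comm. Pure Appl. Math. 64 (2011), 1384--1415.

\bibitem{verchota84}
G. Verchota, \emph{Layer potentials and regularity for the Dirichlet problem for
Laplace's equation in Lipschitz domains}, J. Funct. Anal. 59 (1984), 572--611.

\bibitem{yomdin08}
Y. Yomdin, \emph{Analytic reparametrization of semi-algebraic sets},
J. Complexity 24 (2008), 54--76.

\end{thebibliography}

\end{document}
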